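\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\pat}{pat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gap}{gap}

\title{Polynomial mixing in low temperature Potts models\\
with monochromatic boundary in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Glauber dynamics for the $q$-state ferromagnetic Potts model with a
monochromatic boundary mixes in polynomial time on every finite subset of $\Z^d$,
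for all $q$, all $d\ge3$ and all sufficiently low temperatures. The model is not
monotone when $q\ge3$. We compare it with a moving interface through a coupling
that preserves an order as long as the interface configuration is typical.
\end{abstract}
\maketitle

\section{Introduction}

The ferromagnetic Potts model is the basic lattice model with several equivalent
ordered phases, and its Glauber dynamics describes how domains of these phases
coarsen. At low temperature the dynamics can be very slow. On a torus of side $L$ in
dimension $d$, changing phase can take time $\exp(\Omega(L^{d-1}))$ \cite{BCT12}.
This bottleneck should disappear when all boundary spins have the same colour.
Domains of the other colours are then expected to shrink by mean curvature and to
vanish in time about $L^2$ \cite{Lif62,HF87}.

Proving any polynomial bound is a long-standing problem, usually posed for the Ising
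case $q=2$ \cite[Open Problems, Question 1]{LP17}. The Potts model in dimension
$d\ge3$ combines two difficulties. Flat interfaces are rigid, so the planar arguments
based on Brownian fluctuations do not apply. Also, the dynamics is not monotone for
$q\ge3$, so one cannot reduce to a single droplet, and a foam of many colours has to
be handled. In this paper we prove a polynomial bound in this setting.

Let $\Lambda\subset\Z^d$ be finite. A configuration $\sigma$ gives each site a colour
in $\{1,\dots,q\}$, with colour $1$ outside $\Lambda$. An edge is \emph{satisfied} if
its endpoints have the same colour. The Gibbs distribution at inverse temperature
$\beta$ is
\[
\pi(\sigma)\propto\exp\big(\beta\cdot\#\{\text{satisfied edges meeting }\Lambda\}\big).
\]
In the Glauber dynamics, every site of $\Lambda$ is resampled at rate $1$ from $\pi$
conditioned on the other sites. The mixing time $t_{\rm mix}$ is the first time at
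which the chain is within total variation distance $1/4$ of $\pi$ from every initial
state.

\begin{theorem}\label{thm:main}
For all $d\ge3$ and $q\ge2$ there is $\beta_0=\beta_0(d,q)$ with the following
property. For every $\beta\ge\beta_0$ there is $C=C(d,q,\beta)$ such that, for every
finite $\Lambda\subset\Z^d$ with $|\Lambda|\ge2$, the Glauber dynamics for the
$q$-state Potts model on $\Lambda$ with monochromatic boundary satisfies
$t_{\rm mix}\le|\Lambda|^{C}$.
\end{theorem}

The shape of $\Lambda$ and the initial state are arbitrary. The exponent we obtain is
large, so the predicted $L^2$ law is not proved here. We also do not reach the
critical temperature.

For $q\ge3$ and $d\ge3$, we know of no earlier bound for a box of side $L$ below the
general cutwidth bound $\exp(O(L^{d-1}))$ \cite{BKMP05}. Gheissari and Sinclair
\cite{GSi22} single out the lack of monotonicity as a major obstacle for the low
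temperature Potts dynamics, even when it starts from a ground state.

The closest results concern $q=2$. In the plane, the bound
$\exp(L^{1/2+o(1)})$ of Martinelli \cite{Mar94} was lowered to $\exp(L^{o(1)})$ by
Martinelli and Toninelli \cite{MT10}, and to $L^{O(\log L)}$ by Lubetzky, Martinelli,
Sly and Toninelli \cite{LMST13}. Ganguly and Gheissari \cite{GG26} recently obtained a
polynomial bound. The last two results hold at all subcritical temperatures. For
$d\ge3$, Sugimine \cite{Sug02} proved $\exp(L^{d-2+o(1)})$ for large $\beta$, and
nearly quadratic bounds are known at zero temperature \cite{CMST11,Lac13}.

\subsection{Typical-case comparison}

Our approach is in the spirit of an idea of Feng, Guo and Yang \cite{FGY26}. In the
local-to-global argument of Mossel and Sly \cite{MS13}, they require spatial mixing
only for the boundary conditions that the chain typically produces. Random boundary
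conditions play a related role in \cite{MT10}. Typical-case conditions appear twice in our proof. Local mixing
and spatial mixing are proved only for typical boundary conditions of thin strips.
Monotonicity itself is also required only for typical states of the comparison chain.

Several ingredients are borrowed. We use the Edwards--Sokal coupling \cite{ES88}.
The order obtained by separating one colour from the others is related to
\cite{CM97,Hag99}. Helical boundary conditions go back to \cite{KW41}, and
Lemma~\ref{lem:unsat} is a chessboard estimate in the style of \cite{FILS78}.
Exchanging two samples on their disagreement components comes from \cite{vdB93,She05},
and its use in canonical paths from \cite{JS89}. See \cite{GSt26} for a recent use of
equilibrium disagreements in low temperature sampling.

\section{Proof overview}

\subsection{Typical-case monotonicity}
Open each satisfied edge with probability $p=1-e^{-\beta}$. The \emph{pattern} of a
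state consists of the sites of $\Lambda$ whose colour is not $1$, together with the
open edges between them. We study a chain that can also recolour clusters enclosed by
$O(\log L)$ edges. Glauber dynamics simulates it at polynomial cost.

This chain preserves inclusion of patterns, with one exception: the larger state may
have two adjacent large clusters of different colours, both different from $1$. The
smaller state is unrestricted. Hence an arbitrary foam stays below any comparison
chain whose large clusters in $\Lambda$ have only colours $1$ and $2$. Outside
$\Lambda$ the true chain has colour $1$, so there we may change the comparison chain
freely.

\subsection{Moving an interface by a symmetry}
The comparison chain pushes an interface between colours $2$ and $1$ across $\Lambda$.
It lives on a torus glued with a shift. For $d=3$, one should picture a flat interface
with a single step, which runs in direction $e_1$. The translation $T$ by $e_2$
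preserves the Gibbs measure and moves the step by one unit. Polynomially many
translations move the interface through the whole torus.

We freeze one cross-section outside $\Lambda$ and repeatedly replace it by its
translate. To show that the rest follows, we translate the configuration on one side
of a strip of logarithmic width, refill the strip, and move the strip around the
torus. Consecutive measures in this sequence differ only inside a strip.

\subsection{Strips with typical boundary conditions}
We need two facts about a typical strip. Translating one of its sides changes its
partition function by a polynomial factor, and the dynamics inside it relaxes in
polynomial time up to a small error. Both follow from one estimate: disagreement
components of two samples have cross-sections of size $O(\log L)$. We obtain it from
transfer matrix inequalities, without describing the interface.

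\section{Preliminaries}

Constants $C$ depend only on $(d,q,\beta)$, and constants $\kappa$ only on $d$. They
may change from line to line. We take $\beta$ large in terms of $(d,q)$, and $L$ large
in terms of $(d,q,\beta)$. Until Section~\ref{sec:final} we assume
\[
\Lambda\subseteq[4L,5L)^d,\qquad\text{and we put}\quad\Lambda'=[2L,7L)^d.
\]
The parameters are
\[
n=10L,\quad m=n^{2d+8},\quad Q=n^{d-2}m,\quad N=nQ,\quad
w=\lceil\log N\rceil,\quad\eta=N^{-2},\quad\eps=\frac q{e^\beta-1}.
\]
One more integer $r<L$, of order $\log n$, is chosen in \eqref{eq:r}. The constants do
not depend on it.

\subsection{Markov chains}
A \emph{heat-bath move} for a measure $\nu$ is given by a partition of the state
space. It resamples the state from $\nu$ conditioned on the current class. Running a
family of such moves, each at rate $1$, gives a reversible semigroup $P_t$. Its
Dirichlet form $\cE(f)$ is the sum, over the moves, of the expected conditional
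variance of $f$. The spectral gap is $\gap=\inf_f\cE(f)/\Var_\nu f$. We use three
standard facts (see \cite{LP17}).
\begin{itemize}
\item If $0\le f\le1$, then $\cE(P_tf)\le1/t$.
\item If copies started from any two states can be coupled to agree at time $t$ with
probability at least $\alpha$, then $\gap\ge\alpha/t$.
\item $t_{\rm mix}\le\gap^{-1}\log(4/\min_\sigma\nu(\sigma))$.
\end{itemize}

\subsection{Cells}
A set of edges is \emph{square-connected} if it is connected under the relation of
lying on a common unit square. At most $\kappa^s$ such sets of size $s$ contain a
given edge. If $H\subset\Z^d$ is finite and both $H$ and its complement are connected,
then the edge boundary $\partial H$ is square-connected \cite{Tim13}.

We call such an $H$ a \emph{cell} if $|\partial H|\le r$. A cell has diameter at most
$r$ and at most $r$ sites in each hyperplane $\{v_1=j\}$. At most $\kappa^r$ cells
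contain a given site. A set is \emph{small} if it is contained in a cell.

\subsection{Helical tori}
Identify the colours with $\Z_q$. For $1\le k\le d+1$, a configuration of $G_k$ is a
map $\sigma:\Z^d\to\Z_q$ such that, for all $v$ and all $i\le d-1$,
\[
\sigma(v+ne_i)=\begin{cases}\sigma(v)&i<k,\\ \sigma(v+e_{i+1})&i\ge k,\end{cases}
\qquad
\sigma(v+me_d)=\begin{cases}\sigma(v)&k=d+1,\\ \sigma(v)-1&k\le d.\end{cases}
\]
It is determined by arbitrary values on $[0,n)^{d-1}\times[0,m)$. The set of satisfied
edges is periodic, and so is the set where two configurations disagree. Both are
therefore defined on a quotient torus with $N$ sites, which we also call $G_k$. Every
nonzero period has $\ell^\infty$-norm at least $n$.

A configuration has weight $\exp(\beta\cdot\#\{\text{satisfied edges of }G_k\})$.
The weight is invariant under translations and under adding a constant to all colours.
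Let $Z_k$ be the total weight and $s_k=\log(Z_{k+1}/Z_k)$. The weights of $G_d$ and
$G_{d+1}$ differ only through $n^{d-1}$ edges, so
\begin{equation}\label{eq:sd}
s_d\le\beta n^{d-1}.
\end{equation}

Let $\mu$ be the Gibbs measure of $G_2$, and let $(T\sigma)(v)=\sigma(v+e_2)$. The
\emph{column} $\sigma_x$ is the restriction of $\sigma$ to $\{v_1=x\}$. The defining
relations give $T^Q\sigma=\sigma-1$.

\subsection{Systems and the Edwards--Sokal coupling}
By a \emph{system} we mean one of the following measures, with its graph and its set
of \emph{active} sites.
\begin{itemize}
\item For $D\subseteq\Lambda'$ and $c\in\{1,2\}$, the Potts measure $\pi^c_D$ on the
box $[0,n)^d$ with all sites outside $D$ fixed to $c$. The active set is $D$. Thus
$\pi=\pi^1_\Lambda$.
\item For a set $\cA$ of columns, $\mu^{\cA}=\mu(\cdot\mid\sigma_0\in\cA)$. All sites
outside column $0$ are active. Colours near a site are read at its representative in
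$[0,n)^{d-1}\times[0,m)$.
\end{itemize}
For a system $\nu$, let $\cE_\nu$ be the Dirichlet form of Glauber dynamics on the
active sites. Write $\sigma^{A\to c}$ for $\sigma$ with the set $A$ recoloured $c$.
At an active site every colour has conditional probability at least $1/C$, so
\begin{equation}\label{eq:flip}
\sum_{v\text{ active}}\sum_c\E_\nu\big(f(\sigma)-f(\sigma^{v\to c})\big)^2\le C\cE_\nu(f).
\end{equation}

For a law $\rho$ on configurations, let $\bar\rho$ be the law of the \emph{state}
$(\sigma,\omega)$, where $\sigma\sim\rho$ and $\omega$ contains each satisfied edge
independently with probability $p=1-e^{-\beta}$. Edges in $\omega$ are \emph{open},
the others are \emph{closed}, and the components of $\omega$ are \emph{clusters}. For
a system, $\bar\nu(\sigma,\omega)\propto(e^\beta-1)^{|\omega|}$ on its support.

Under $\bar\pi^c_D$, the set $\omega$ follows a random-cluster measure. Given all other
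edges, an edge is closed with probability at most $q/(e^\beta-1+q)$
\cite[Sections 1.4 and 3.1]{Gri06}. Hence, for every edge set $F$,
\begin{equation}\label{eq:pure}
\pi^c_D(F\text{ is unsatisfied})\le\bar\pi^c_D(F\text{ is closed})\le\eps^{|F|}.
\end{equation}
Here and below, a set of edges is unsatisfied or closed if all its edges are.

\section{Mixing from typical-case monotonicity}\label{sec:mono}

A cluster is \emph{movable} if it is small and all its sites are active.

\begin{definition}[Cluster dynamics]
The cluster dynamics of a system $\nu$ runs the following heat-bath moves for
$\bar\nu$, each at rate $1$.
\begin{itemize}
\item[(V)] For each active $v$: if $v$ has colour $1$ or has no open edge, resample
its colour and its edges, conditioned on this property. Otherwise do nothing.
\item[(E)] For each edge $e=\{x,y\}$: call $e$ \emph{loose} if $x,y\in\Lambda$,
neither has colour $1$, they lie in different clusters of $\omega\setminus e$, and one
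of these two clusters is movable. If $e$ is loose, choose such a cluster by a fixed
rule depending on $\omega\setminus e$. Resample its colour together with the state of
$e$, conditioned on the colour not being $1$. If $e$ is not loose, resample only the
state of $e$.
\item[(R)] Only when $\nu=\pi$: give every small cluster of colour other than $1$ an
independent uniform colour other than $1$, and resample all edges between sites of
colour $1$.
\end{itemize}
Its Dirichlet form is denoted by $\cE^*_\nu$. The total rate is at most $(d+2)N$.
\end{definition}

The pattern $\pat(\sigma,\omega)$ is the set of sites of $\Lambda$ whose colour is not
$1$, together with the open edges between them. A state is \emph{coherent} if every
site of $\Lambda$ with colour outside $\{1,2\}$ lies in a movable cluster.

\begin{lemma}[Typical-case monotonicity]\label{lem:mono}
Let $X$ be the cluster dynamics of $\pi^1_D$ with $D\subseteq\Lambda$. Let $Y$ be the
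cluster dynamics of a system in which every inactive site of $\Lambda$ has colour $2$.
If $\pat X_0\subseteq\pat Y_0$, then the chains can be coupled so that
$\pat X_t\subseteq\pat Y_t$ up to the first time at which $Y$ is not coherent.
\end{lemma}

\begin{proof}
Only (V) moves at sites of $\Lambda$ and (E) moves at edges inside $\Lambda$ change a
pattern, and they change it only at that site or edge. Use common clocks for them.

Consider (V) at $v$. There is nothing to prove if $v$ is inactive in either chain, or
if in $Y$ it has an open edge and a colour other than $1$. Otherwise both chains
resample $v$. It then enters the pattern with probability $(q-1)/(q-1+e^{\beta k})$,
where $k$ counts its neighbours of colour $1$. This count is at least as large in $X$
as in $Y$, because $X$ has colour $1$ outside $\Lambda$.

Consider (E) at $e=\{x,y\}$. We may assume $x,y\in\pat X$. A loose edge opens with
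probability $\hat p=(e^\beta-1)/(e^\beta+q-2)\le p$. Any other edge opens with
probability $p$ if it is satisfied, and never otherwise. After deleting $e$, the
clusters of $x$ and $y$ in $X$ are contained in their clusters in $Y$, and they consist
of active sites. So if $e$ is loose in $Y$, it is loose in $X$, and the two
probabilities agree.

Suppose $e$ is not loose in $Y$. If it were unsatisfied there, one endpoint would have
a colour outside $\{1,2\}$, and coherence would make $e$ loose. So $e$ opens in $Y$
with probability $p$, the largest possible value. In every case a common uniform
variable preserves the inclusion.
\end{proof}

The comparison chain will pass through a sequence of systems.

\begin{definition}[Good step]
Let $\nu$ be a system, $\rho$ a law on its configurations, and $K\ge1$. The pair
$(\rho,\nu)$ is \emph{$K$-good} if $\rho(d\rho/d\nu>K)\le\eta$ and
\[
|\E_\rho f-\E_\nu f|\le K\sqrt{\cE_\nu(f)}+\eta\qquad\text{for all }0\le f\le1.
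\]
\end{definition}

\begin{lemma}\label{lem:step}
Let $(\rho,\nu)$ be $K$-good and $t=K^2N^5$. Let $Y$ be the cluster dynamics of $\nu$
with $Y_0\sim\bar\rho$. Then the law of $Y_t$ is within $2\eta$ of $\bar\nu$ in total
variation. If $\bar\nu(\mathcal B)\le K^{-3}N^{-9}$, then $Y$ visits $\mathcal B$
during $[0,t]$ with probability at most $2\eta$.
\end{lemma}

\begin{proof}
For a function $F$ of states, put $\bar F(\sigma)=\E[F\mid\sigma]$. We first show
$\cE_\nu(\bar F)\le C\cE^*_\nu(F)$. Fix an active $v$, and let $F_v(\sigma)$ be the
mean of $F$ given $\sigma$ and given that all edges at $v$ are closed. Given $\sigma$,
edges are independent, and this event has probability at least $e^{-2d\beta}$. By
Jensen's inequality and the Efron--Stein inequality,
\[
\E(\bar F-F_v)^2\le C\sum_{e\ni v}\E\Var(F\mid\sigma,\omega\setminus e).
\]
Each term on the right is at most the contribution of the (E) move at $e$, whose
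partition is coarser.

The edges not at $v$ have the same law given $\sigma$ and given $\sigma^{v\to c}$. If
$v$ has no open edge, then $(\sigma,\omega)$ and $(\sigma^{v\to c},\omega)$ lie in one
class of the (V) move at $v$, and each has conditional probability at least $1/C$. So
$\E(F_v(\sigma)-F_v(\sigma^{v\to c}))^2$ is at most $C$ times the contribution of that
move. The triangle inequality and a sum over $v$ give the claim.

Now let $0\le F\le1$. Applying goodness to $\overline{P_tF}$ gives
$|\E F(Y_t)-\E_{\bar\nu}F|\le K\sqrt{C/t}+\eta\le2\eta$.

In the stationary chain, the state after each clock ring has law $\bar\nu$. So $Y$
visits $\mathcal B$ with probability at most
$\eta+K(1+(d+2)Nt)\,\bar\nu(\mathcal B)\le2\eta$.
\end{proof}

The next two propositions contain all the equilibrium estimates. They are proved in
Sections~\ref{sec:glue} and~\ref{sec:phases}.

\begin{proposition}[Good steps]\label{prop:good}
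There is $K\le n^C$, independent of $r$, such that the following hold.
\begin{enumerate}
\item Let $D,D'\subseteq\Lambda'$ differ in at most one site. Let $\rho$ be obtained
from $\pi^c_D$ by resetting all sites outside $D'$ to $c$. Then $(\rho,\pi^c_{D'})$ is
$K$-good.
\item If $\mu(\sigma_0\in\cA)\ge1/(2q)$, then there is $\rho$ with the same marginal on
$\Lambda$ as $\mu^\cA$ such that $(\rho,\mu^{T\cA})$ is $K$-good.
\end{enumerate}
\end{proposition}

\begin{proposition}[Phases]\label{prop:phases}
Let $\delta_0=n^{-2d-1}$. There is $\cA$ with $\mu(\sigma_0\in\cA)\ge1/(2q)$ such that
the following hold, where $\mu_i=\mu^{T^i\cA}$.
\begin{enumerate}
\item On $\Lambda$, the measure $\mu_0$ is within total variation distance $\delta_0$
of a mixture of the $\pi^2_D$ with $\Lambda\subseteq D\subseteq\Lambda'$. The same
holds for $\mu_Q$ and the $\pi^1_D$.
\item For $0\le i\le Q$, a state drawn from $\bar\mu_i$ is coherent except with
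probability $CNe^{-r}$.
\item Under every $\bar\pi^c_D$, all clusters of colour other than $c$ are movable
except with probability $CNe^{-r}$.
\end{enumerate}
\end{proposition}

With $K$ from Proposition~\ref{prop:good}, we set
\begin{equation}\label{eq:r}
t=K^2N^5,\qquad r=\lceil\log(K^3N^{11})\rceil\le C\log n.
\end{equation}
Then Lemma~\ref{lem:step} applies to the exceptional sets of
Proposition~\ref{prop:phases}.

\begin{theorem}\label{thm:cluster}
The cluster dynamics of $\pi$ has spectral gap at least $n^{-C}$.
\end{theorem}

\begin{proof}
Let $X$ be this chain, with any initial law, and let $\zeta_s$ be the law of
$\pat X_s$. Write $\hat\rho$ for the law of the pattern under $\bar\rho$. It depends
only on the marginal of $\rho$ on $\Lambda$. For two laws on patterns, write
$\zeta\preceq_\delta\zeta'$ if they have a coupling in which the first is contained in
the second with probability at least $1-\delta$.

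Let $(\rho,\nu)$ be $K$-good, where $\nu$ is some $\pi^2_D$, some $\mu_i$, or some
$\pi^1_D$ with $D\supseteq\Lambda$. Lemmas~\ref{lem:mono} and~\ref{lem:step} give
\begin{equation}\label{eq:step}
\zeta_s\preceq_\delta\hat\rho\quad\Longrightarrow\quad
\zeta_{s+t}\preceq_{\delta+4\eta}\hat\nu.
\end{equation}
We use at most $2Q$ consecutive steps, so their errors add up to less than $\delta_0$.

\emph{Entering phase $2$.} Compare $X$ with the dynamics of $\pi^2_\emptyset$ started
with all edges open. This chain starts from the largest pattern and is always coherent.
It is stationary once every edge has been updated. So
$\zeta_t\preceq_\eta\hat\pi^2_\emptyset$. Given $D\subseteq\Lambda'$, add its sites one
at a time using Proposition~\ref{prop:good}(1). Repeat the last set so that there are
exactly $n^d$ steps. Averaging over $D$ as in Proposition~\ref{prop:phases}(1), we
obtain domination by $\hat\mu_0$, with an extra error $\delta_0$.

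\emph{Moving the interface.} By Proposition~\ref{prop:good}(2) and \eqref{eq:step},
$Q$ more steps give domination by $\hat\mu_Q$.

\emph{Shrinking the domain.} With an extra error $\delta_0$, replace $\hat\mu_Q$ by a
mixture of the $\hat\pi^1_D$. Condition on $D$ in the coupling, and remove the sites of
$D\setminus\Lambda$ one at a time, again in exactly $n^d$ steps. Resetting such a site
does not change the marginal on $\Lambda$. After averaging over $D$, we have domination
by $\hat\pi$.

\emph{The lower bound.} Make $|\Lambda|$ more steps with $\rho=\nu=\pi$, ending at a
time $s_*\le n^C$. Then $\zeta_{s_*}\preceq_{3\delta_0}\hat\pi$. Apply
Lemma~\ref{lem:step} to the exceptional set of Proposition~\ref{prop:phases}(3).
Throughout any one of these steps, except with probability $3\delta_0$, the pattern of
$X$ lies inside a pattern with only small clusters. In that case $X$ is coherent.

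During these same steps we may therefore use $X$ as the \emph{upper} chain in
Lemma~\ref{lem:mono}. The lower chain starts from $\pi^1_\emptyset$, whose pattern is
empty, and adds one site of $\Lambda$ in each step. Each step costs at most
$3\delta_0+2\eta$. With $\delta=4L^d\delta_0\le n^{-d-1}$ we conclude that
\[
\hat\pi\preceq_\delta\zeta_{s_*}\preceq_\delta\hat\pi.
\]

\emph{Coupling.} Glue these two couplings. The two outer patterns have the same
expected size, and every pattern has size at most $(d+1)L^d$. So the probability that
the three patterns are nested but not equal is at most $2\delta(d+1)L^d$. Hence
$\zeta_{s_*}$ is within $o(1)$ of $\hat\pi$, uniformly in the initial state.

Thus any two copies of $X$ can be coupled so that, with probability at least $1/2$,
they have the same pattern at time $s_*$ and all its clusters are small. With
probability at least $1/(2(d+2)N)$, the next clock rings within unit time and belongs to
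(R). This move can be coupled to make the states equal. So the gap is at least
$1/(4(d+2)N(s_*+1))$.
\end{proof}

\section{Disagreement bound and local mixing}\label{sec:dis}

A \emph{strip} of width $b$ is a finite graph $S$ of maximum degree at most $2d$ with a
\emph{level} function $\ell:S\to\{0,\dots,b\}$, subject to two conditions. Adjacent
vertices differ in level by at most $1$. A spanning subgraph of $S$ is a disjoint union
of \emph{sheets}, each a cylindrical grid $\Z_k\times\{0,\dots,b\}$ with
$k>b$, whose second coordinate is the level.

Extend each sheet to $\Z_k\times\Z$. In this section, $\partial\cD$ denotes the set of
edges of the extended sheets with exactly one endpoint in $\cD\subseteq S$. A random
set $\cD$ is \emph{$\theta$-sparse}, where $\theta\ge1$, if
\[
\Pr[F\subseteq\partial\cD]\le\theta\,\eps_1^{|F|}\quad\text{for all }F,
\qquad\text{where }\eps_1=10\eps^{1/5}.
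\]
The following condition is sufficient:
\begin{equation}\label{eq:five}
\partial\cD\subseteq W_1\cup\dots\cup W_5,\qquad
\Pr[F\subseteq W_i]\le\theta\eps^{|F|}\ \text{ for all $i$ and $F$}.
\end{equation}
Indeed, some $W_i$ contains a fifth of $F$, and there are at most $5\cdot2^{|F|}$
choices of $i$ and of that subset. No independence is needed.

\begin{lemma}\label{lem:slice}
Let $\cD$ be $\theta$-sparse, $\Gamma\subseteq S$, $0\le j\le b$ and $u>0$. The
probability that at least $u$ vertices of level $j$ are joined to $\Gamma$ by paths of
$S$ inside $\cD$ is at most
\[
\theta\exp\Big(-u+\sum_{v\in\Gamma}e^{-|\ell(v)-j|}\Big).
\]
\end{lemma}

\begin{proof}
A \emph{patch} is a component of $\cD$ for the sheet edges. Its \emph{hull} $H$ is
obtained by adding the finite components of its complement in the extended sheet.
Distinct patches have disjoint hull boundaries, all contained in $\partial\cD$.

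Let $s=|\partial H|$. Each line $\{z\}\times\Z$ that meets $H$ contains two boundary
edges, so $H$ has at most $s$ vertices in each level. Also $H$ meets at most $s$
levels: either each of them contains a boundary edge, or $H$ contains a whole cycle and
$s\ge2k$. The complement of $H$ has at most two components. By planar duality the
boundary of each is a dual cycle. For $v\in H$, this cycle crosses the line through $v$
within distance $s$ of $v$. So at most $\kappa^s$ possible hulls with boundary size $s$
contain $v$.

Take the patches joined to $\Gamma$ inside $\cD$. Choose a spanning forest of their
adjacency graph, with each tree rooted at a patch meeting $\Gamma$. Repeatedly delete
childless patches that miss level $j$. Mark one vertex in each remaining patch: a
vertex of $\Gamma$ for a root, and a neighbour of the parent patch otherwise. The marks
are distinct. On the event in the lemma, the hulls of this forest satisfy
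$\sum|\partial H|\ge u$. A union bound gives probability at most
\[
\theta e^{-u}\sum_{\text{marked forests}}\ \prod_H(e\eps_1)^{|\partial H|}
\le\theta e^{-u}\prod_{v\in\Gamma}(1+\phi(v)).
\]
Here $\phi(v)$ is the same sum over single trees with root mark $v$ in which every
childless hull meets level $j$.

It remains to show $\phi(v)\le e^{-|\ell(v)-j|}$. Let $\phi_h$ count trees with at most
$h$ generations, so $\phi_0=0$. Let $H^+$ be $H$ together with its neighbours in $S$.
Then
\[
\phi_{h+1}(v)\le\sum_{H\ni v}(e\eps_1)^{|\partial H|}
\Big[\prod_{x\in H^+}(1+\phi_h(x))-\mathbf 1\{H\text{ misses level }j\}\Big].
\]
Suppose the bound holds for $\phi_h$. Let $a$ be the distance from $j$ to the set of
levels of $H$. Then $\sum_{x\in H^+}\phi_h(x)\le\kappa se^{-a}$. The bracket is
therefore at most $e^{2\kappa s-a}$, where for $a\ge1$ we use $e^z-1\le ze^z$. Since
$a\ge|\ell(v)-j|-s$, after increasing $\kappa$ we get
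\[
\phi_{h+1}(v)\le e^{-|\ell(v)-j|}\sum_{s\ge1}(\kappa\eps_1)^s\le e^{-|\ell(v)-j|}.
\qedhere
\]
\end{proof}

This gives local mixing for typical boundary conditions, in the form of a Poincar\'e
inequality with an additive error. Let $\Var_A$ denote the variance conditioned on all
sites outside $A$.

\begin{lemma}\label{lem:local}
Let $\nu$ be a system. Let $A$ be a set of active sites whose induced graph lies in a
strip with at most $N$ vertices and $n$ levels. Draw $\sigma\sim\nu$ and obtain
$\sigma'$ by resampling $A$. If $\cD=\{\sigma\ne\sigma'\}$ is $\theta$-sparse, then for
$0<\delta<1$ and $0\le f\le1$,
\[
\E_\nu\Var_Af\le(\theta N/\delta)^C\,\cE_\nu(f)+\delta.
\]
\end{lemma}

\begin{proof}
Let $u=\log(e\theta Nn/\delta)$. Apply Lemma~\ref{lem:slice} to every singleton and
every level. Except with probability $\delta$, each component of $\cD$ has at most $u$
vertices in each level. Call this event $\mathcal G$.

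Order $\cD$ component by component, and by level within a component, using a rule that
depends only on $\cD$. For $v\in\cD$, let $\Phi_v$ exchange $\sigma$ and $\sigma'$ on
the vertices before $v$. This is an involution on pairs, and it preserves $\cD$. The
weight of an edge in the pair can change only if both endpoints are in $\cD$ and
exactly one is exchanged. It then changes by a factor of at most $e^{2\beta}$. On
$\mathcal G$ there are at most $2du$ such edges, since each meets the component of $v$
at level $\ell(v)$.

Telescope from $\sigma$ to $\sigma'$ along this order. Cauchy--Schwarz and the change
of variables $\Phi_v$ give
\[
\E\big[(f(\sigma)-f(\sigma'))^2;\mathcal G\big]
\le Ne^{4d\beta u}\sum_{v\in A}\sum_c\E\big(f(\sigma)-f(\sigma^{v\to c})\big)^2.
\]
Now use \eqref{eq:flip} and $2\E\Var_Af=\E(f(\sigma)-f(\sigma'))^2$.
\end{proof}

\section{Constructing the good steps}\label{sec:glue}

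\subsection{Transfer matrices}

\begin{lemma}\label{lem:unsat}
Let $k\le d$, and let $F$ be a set of edges of $G_k$ in direction $e_i$. Then
$s_k\ge0$, and the Gibbs probability that $F$ is unsatisfied is at most
\begin{enumerate}
\item $\eps^{|F|}$, if $i<k$;
\item $e^{s_k}\eps^{|F|}$, if $i=k$;
\item $e^{js_k/n}\eps^{|F|}$, if $i=k\ge2$ and $F$ lies in $j$ of the $n$ layers
$\{v_{k-1}=\mathrm{const}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $G_k$ into layers perpendicular to $e_i$. Their number $h$ is $n$, or $m$ if $i=d$.
The transfer matrix is $M=V^{1/2}BV^{1/2}$. Here $V$ is diagonal and records the weight
inside a layer. The matrix $B$ is the tensor product, over the sites of a layer, of
$(e^\beta-1)I+J$, where $J$ is the $q\times q$ all-ones matrix. So $M$ is symmetric and
positive definite. If $i<k$, then $Z_k=\Tr M^h$. If $i=k$, then
\begin{equation}\label{eq:trace}
Z_{k+1}=\Tr M^h,\qquad Z_k=\sum_aM^h(a,Ua),\qquad M(Ua,Ub)=M(a,b).
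\end{equation}
Here $U$ translates a layer configuration by $e_{k+1}$, or subtracts $1$ from it if
$k=d$.

Requiring a set $F_x$ of edges between layers $x$ and $x+1$ to be unsatisfied replaces
the corresponding factors by $J-I$. This matrix commutes with $(e^\beta-1)I+J$, and
their ratio has norm at most $\eps$. So $M$ is replaced by
$M_x=V^{1/2}B^{1/2}R_xB^{1/2}V^{1/2}$ with $\|R_x\|\le\eps^{|F_x|}$. H\"older's
inequality for Schatten norms gives $\|M_x\|_h\le\eps^{|F_x|}\|M\|_h$. Applying it
again, for any permutation matrix $P$,
\[
|\Tr(M_0\cdots M_{h-1}P)|\le\eps^{|F|}\Tr M^h.
\]
This proves (1) and (2). Taking $F=\emptyset$ in (2) gives $s_k\ge0$.

For (3), let $M$ be the transfer matrix in direction $e_{k-1}$, and let $F_x$ be the
part of $F$ in layer $x$. Let $I_x$ be the diagonal indicator that $F_x$ is
unsatisfied, and put $M_x=M^{1/2}I_xM^{1/2}$. The probability is
\[
\Tr(M_0\cdots M_{n-1})/Z_k\le\prod_x(\Tr M_x^n/Z_k)^{1/n}.
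\]
The ratio $\Tr M_x^n/Z_k$ is the probability that the copies of $F_x$ in all $n$ layers
are unsatisfied. It equals $1$ if $F_x=\emptyset$, and it is at most
$e^{s_k}\eps^{n|F_x|}$ by (2).
\end{proof}

\subsection{Translating one side of a strip}
Fix $1\le k\le d-1$, and let $\sigma$ follow the Gibbs measure of $G_{k+1}$. Let $M$ be
the transfer matrix in direction $e_k$, and $U$ the translation by $e_{k+1}$. Let $a$
and $b$ be the configurations on the layers $v_k=0$ and $v_k=w$. Define
\[
g(a,b)=\frac{M^w(Ua,b)}{M^w(a,b)},\qquad g'(a,b)=\frac{M^w(a,Ub)}{M^w(a,b)}.
\]
The pair $(a,b)$ has law $M^w(a,b)M^{n-w}(b,a)/Z_{k+1}$. By \eqref{eq:trace},
\begin{equation}\label{eq:mean}
\E g=\E g'=e^{-s_k}\le1.
\end{equation}

\begin{lemma}\label{lem:glue}
Let $\theta_1=e^{(w+1)s_2/n}$, and $\theta_k=e^{2s_{k+1}/n}$ for $k\ge2$. For all
$u>0$,
\[
\Pr\big[gg'<\tfrac12e^{-2\beta u}\big]\le2\theta_ke^{1-u}.
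\]
\end{lemma}

\begin{proof}
View $S=\{0\le v_k\le w\}$ as a strip with level $v_k$. Its sheets are spanned by $e_k$
and $e_l$, where $l=1$ if $k\ge2$ and $l=2$ if $k=1$. Obtain $\sigma'$ from $\sigma$ by
resampling levels $1,\dots,w-1$. Put $\tau=U\sigma'$, which again has the Gibbs law,
and let $\cD=\{v\in S:\sigma(v)\ne\tau(v)\}$.

We check \eqref{eq:five}. An edge of $\partial\cD$ inside $S$ is unsatisfied in
$\sigma$ or in $\tau$, and has direction $e_k$ or $e_l$. This gives four sets. An edge
of $\partial\cD$ leaving $S$ is determined by its endpoint $v\in\cD$, of level $0$ or
$w$. There $\tau(v)=\sigma(v+e_{k+1})$, so $\{v,v+e_{k+1}\}$ is unsatisfied in
$\sigma$. This gives the fifth set. By parts (1) and (3) of Lemma~\ref{lem:unsat} for
$G_{k+1}$, the set $\cD$ is $\theta_k$-sparse.

Let $\mathcal G$ be the event that fewer than $u$ vertices of level $w$ are joined to
level $0$ inside $\cD$. Since $Ne^{-w}\le1$, Lemma~\ref{lem:slice} gives
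$\Pr[\mathcal G^c]\le\theta_ke^{1-u}$.

Given $(a,b)$, the restrictions of $\sigma$ and $\tau$ to $S$ are independent, with
boundary layers $(a,b)$ and $(Ua,Ub)$. Exchange them on all vertices of level less than
$w$ that are joined to level $0$ inside $\cD$. This map is injective, and the new
boundary layers are $(Ua,b)$ and $(a,Ub)$. On $\mathcal G$, fewer than $u$ edges inside
$\cD$ have exactly one exchanged endpoint. Therefore
\[
M^w(a,b)\,M^w(Ua,Ub)\Pr[\mathcal G\mid a,b]\le e^{2\beta u}M^w(Ua,b)\,M^w(a,Ub).
\]
That is, $gg'\ge e^{-2\beta u}\Pr[\mathcal G\mid a,b]$. By Markov's inequality,
$\Pr[\mathcal G\mid a,b]<1/2$ with probability at most $2\Pr[\mathcal G^c]$.
\end{proof}

\begin{lemma}\label{lem:twist}
We have $s_2\le Cn$. Moreover, for $k=1$ and $0<\delta<1$, there is
$K_1\le(n/\delta)^C$ such that $\Pr[g<1/K_1]\le\delta$ and $\Pr[g'<1/K_1]\le\delta$.
\end{lemma}

\begin{proof}
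For $2\le k\le d-1$, take $u=\log\theta_k+3$ in Lemma~\ref{lem:glue}. The exceptional
probability is then below $1/2$. By \eqref{eq:mean} and Cauchy--Schwarz,
\[
e^{-s_k}\ge\E\sqrt{gg'}\ge2^{-3/2}e^{-\beta u},
\qquad\text{so}\qquad s_k\le2\beta s_{k+1}/n+3\beta+2.
\]
Starting from \eqref{eq:sd}, downward induction gives $s_k\le Cn^{k-1}$ for all
$k\ge2$.

In particular $\theta_1\le n^C$. For $k=1$, take $u=\log(4e\theta_1/\delta)$. By
\eqref{eq:mean}, $\Pr[g'>2/\delta]\le\delta/2$. So $g\ge\delta e^{-2\beta u}/4$ except
with probability $\delta$. The same argument applies to $g'$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:good}}
For (1), changing one spin changes the weight by a bounded factor, so
$\rho\le C\pi^c_{D'}$. Hence
$|\E_\rho f-\E_{\pi^c_{D'}}f|\le C(\Var_{\pi^c_{D'}}f)^{1/2}$. Make $[0,n)^d$ a strip
with level $v_1$ by closing the lines in direction $e_2$ into cycles. The new edges do
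not meet $\Lambda'$. By \eqref{eq:pure} and \eqref{eq:five}, the disagreement set of
two independent samples is $1$-sparse. Now apply Lemma~\ref{lem:local} with $A=D'$ and
$\delta=N^{-5}$.

For (2), define $\rho_j$ for $0\le j\le n-2w$ as follows.
\begin{itemize}
\item Draw $\sigma\sim\mu$.
\item Put $T\sigma_x$ in column $x$ for $0\le x\le j$, and $\sigma_x$ in column $x$ for
$j+w\le x\le n-w$.
\item Sample the other columns from $\mu$ conditioned on these.
\end{itemize}
Since $M(Ta,Tb)=M(a,b)$, the density of $\rho_j$ at the resulting configuration is
\[
\frac{d\rho_j}{d\mu}=\frac1{g(\sigma_j,\sigma_{j+w})\,g'(\sigma_{n-w},\sigma_0)}.
\]
Apply Lemma~\ref{lem:twist} with $\delta=N^{-4}$. The density is at most
$K_1^2\le n^C$, except with $\rho_j$-probability $2N^{-4}$. Put $\rho_{n-2w+1}=\mu$.

The measures $\rho_j$ and $\rho_{j+1}$ have the same marginal outside a set $A_j$ of
active sites. For $j<n-2w$ it consists of the columns $j<x\le j+w$. For $j=n-2w$ it
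consists of the columns $j<x<n$, because $T\sigma\sim\mu$. So both measures give the
same mean to $\E_\mu[f\mid\text{sites outside }A_j]$. For $0\le f\le1$ it follows that
\[
|\E_{\rho_j}f-\E_{\rho_{j+1}}f|\le4N^{-4}+2K_1^2\big(\E_\mu\Var_{A_j}f\big)^{1/2}.
\]

The set $A_j$ is the interior of a strip of width at most $2w$, with sheets spanned by
$e_1$ and $e_2$. By Lemma~\ref{lem:unsat} and \eqref{eq:five}, resampling $A_j$ gives a
$\theta$-sparse disagreement set, with $\theta=e^{(2w+1)s_2/n}\le n^C$. Apply
Lemma~\ref{lem:local} with $\delta=K_1^{-4}N^{-8}$ and sum over $j$. This yields
\begin{equation}\label{eq:transport}
|\E_{\rho_0}f-\E_\mu f|\le n^C\sqrt{\cE_\mu(f)}+6nN^{-4},
\end{equation}
where $\cE_\mu$ has no moves in column $0$.

Let $\rho$ be $\rho_0$ conditioned on column $0$ lying in $T\cA$. This event has the
same probability, at least $1/(2q)$, under $\rho_0$ and under $\mu$. The set $\Lambda$
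lies in columns $w,\dots,n-w$, so $\rho$ and $\mu^\cA$ agree on $\Lambda$. Conditioning
leaves the density unchanged. Finally, apply \eqref{eq:transport} to $f$ times the
indicator of the event, and divide by its probability. All errors grow by a factor of
at most $2q$ and remain below $\eta$. \qed

\section{Locating the phases}\label{sec:phases}

We need to show that no third phase enters $\Lambda$ while the interface moves. Set
\[
x=v_1\bmod n,\qquad y=v_2+nv_3+\dots+n^{d-2}v_d.
\]
A configuration of $G_2$ is then a function on the cylinder $\Z_n\times\Z$ with
$\sigma(x,y+Q)=\sigma(x,y)-1$. We call $y$ the \emph{row}. Edges in directions $e_1$
and $e_2$ are the usual grid edges of the cylinder, and we call them \emph{planar}.
The box $[0,n)^d$ occupies the rows $[0,n^{d-1})$.

A \emph{$*$-path} makes steps of $\ell^\infty$-length $1$ in $\Z^d$, and distances on
the cylinder count such steps. One step changes the row by less than $n^{d-1}$. A set
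is \emph{$c$-pure} if it contains no $*$-path that avoids colour $c$ and has endpoints
at distance at least $L$. An interval $I$ of rows is $c$-pure if $\Z_n\times I$ is. It
is \emph{impure} if it is $c$-pure for no $c$. Let $I^+$ be $I$ extended by $n$ rows at
each end.

\begin{lemma}\label{lem:impure}
Let $I_1,\dots,I_j$ be intervals such that the $I_i^+$ are disjoint and lie within $Q$
consecutive rows. Under $\mu$, the number $\chi$ of impure ones satisfies
$\E e^{\chi}\le e^{Cn}$.
\end{lemma}

\begin{proof}
We first find a witness for an impure interval $I$. A square-connected set of $L$
unsatisfied planar edges in $\Z_n\times I^+$ counts as a witness. Suppose there is
none. By planar duality, a monochromatic planar path $\gamma$ joins the two end rows of
$I^+$. Let $c$ be its colour.

Consider the sites of $\Z_n\times I^+$ whose colour is not $c$, and let $P$ be a planar
component of them that meets $I$. The edges between $P$ and the component of its
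complement containing $\gamma$ are unsatisfied. They form a cycle in the planar dual of
$\Z_n\times I^+$. If this cycle used one of the two end faces, its pieces would have
fewer than $L$ edges each. They would stay outside $I$ and could not separate $P$ from
$\gamma$. So the cycle has fewer than $L$ edges, does not wind around the cylinder, and
surrounds $P$.

Since $I$ is not $c$-pure, there is a sequence of distinct such components, with
consecutive ones at distance $1$, whose cycles have total length at least $L$. The
cycles are edge-disjoint, and their union is our witness.

A cycle of length $s$ encloses at most $s^2$ sites, and at most $\kappa^s$ such cycles
surround a given site. So there are at most $N\kappa^s$ possible witnesses of size $s$.
Hence $\sum_F\eps^{|F|/2}\le e^{-L}$, where the sum is over all possible witnesses for
$I$.

By Lemma~\ref{lem:unsat}, applied to the more frequent direction, a set $F$ of planar
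edges is unsatisfied with probability at most $e^{s_2}\eps^{|F|/2}$. Witnesses for
different intervals are disjoint. So any $h$ given intervals are all impure with
probability at most $e^{s_2-hL}$. Expanding the product,
\[
\E e^\chi=\E\prod_i\big(1+(e-1)\mathbf 1\{I_i\text{ impure}\}\big)
\le e^{s_2}(1+2e^{-L})^Q\le e^{Cn}.\qedhere
\]
\end{proof}

A \emph{bond} is a minimal nonempty edge cut.

\begin{lemma}\label{lem:bond}
Under $\bar\mu$, every closed bond of $G_2$ is the boundary of a cell, except with
probability $CNe^{-r}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a bond with $s$ edges. Let $Z'$ be the partition function with these edges
deleted. Then $\Pi$ is closed with probability $Z'/Z_2$. Add a uniform element of
$\Z_q$ to all colours on one side of $\Pi$. This preserves the weight of the other
edges, and it satisfies each edge of $\Pi$ with probability $1/q$. By Jensen's
inequality, $Z_2\ge e^{\beta s/q}Z'$.

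Suppose a square-connected component $\Pi'$ of $\Pi$ has fewer than $L$ edges. It lies
in a box of side $L+1$, which we lift to $\Z^d$. Every unit square contains an even
number of its edges. So $\Pi'=\partial H$ for a set $H$ inside that box. By minimality,
$\Pi=\Pi'$, and $H$ and its complement are connected. In particular, a bond with
$s\le r$ bounds a cell.

Every other bond has at most $s/L$ components. Since $(dN)^{1/L}\le2$, there are at
most $N\kappa^s$ bonds of size $s$ in all. Summing $N\kappa^se^{-\beta s/q}$ over $s>r$
proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phases}]
Let $I=[-n^{d+3},n^{d+3}]$, and let $\cA$ be the set of columns for which
$\{0\}\times I$ is $2$-pure. Apply Lemma~\ref{lem:impure} to
$\lfloor Q/(3n^{d+3})\rfloor$ translates of $I$. Jensen's inequality and translation
invariance give
\begin{equation}\label{eq:impure}
\mu(I\text{ is impure})\le Cn^{d+4}/Q=Cn^{-2d-2}.
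\end{equation}
By colour symmetry, $\mu(\sigma_0\in\cA)\ge\mu(I\text{ is $2$-pure})\ge1/(2q)$.

If $\sigma_0\in\cA$ and a subinterval of $I$ with at least $n^d$ rows is $c$-pure, then
$c=2$. Indeed, its part of column $0$ contains a square of side $2L$ in directions
$e_2$ and $e_3$. This square is crossed by a $*$-path of colour $2$ or by a $*$-path
avoiding colour $2$. The second case is excluded by $\cA$, and the first forces $c=2$.

\emph{Part (1).} Under $\mu_0$, reveal all sites outside $\Lambda'$. Then repeatedly
reveal any site of $\Lambda'$ adjacent to a revealed site whose colour is not $2$. Let
$D$ be the set left unrevealed. Its outer neighbours have colour $2$, so the
conditional law on $D$ is that of $\pi^2_D$. If $I$ is $2$-pure, then
$\Lambda\subseteq D$. By \eqref{eq:impure}, this fails with probability at most
$Cn^{-2d-2}\le\delta_0$. The statement for $\mu_Q$ follows from $T^Q\sigma=\sigma-1$.

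\emph{Part (2).} The measure $\bar\mu_i$ is the image of $\bar\mu_0$ under $T^i$. So we
work under $\bar\mu_0$ and consider sites in rows $[0,Q+n^{d-1})$.

Place $n^2$ intervals of $n^d$ rows, with disjoint extensions, in each of
$[-n^{d+3},-n^d]$ and $[n^d,n^{d+3}]$. By Lemma~\ref{lem:impure}, except with
probability $4qe^{Cn-n^2}\le e^{-r}$, neither group is entirely impure. We thus find
$2$-pure intervals $I_-$ and $I_+$, one in each group. Their translates $I_-+Q$ and
$I_++Q$ are $1$-pure. Assume also the conclusion of Lemma~\ref{lem:bond}, whose failure
probability grows by a factor of at most $2q$ under the conditioning.

Take a site in rows $[0,Q+n^{d-1})$ with colour outside $\{1,2\}$. Its cluster in the
cylinder is monochromatic, so it crosses none of the four intervals
\[
I_-,\qquad I_+,\qquad I_-+Q,\qquad I_++Q.
\]
The site lies strictly between the first and the last. Hence the cluster stays in the
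rows spanned by two consecutive ones. Its image in $G_2$ therefore misses a slab of
$n^d$ consecutive rows.

The edges between this image and the component of its complement containing the slab
form a closed bond. That bond bounds a cell. The slab is too large to lie in the cell,
so the cluster is small. A small cluster meeting $\Lambda$ cannot reach column $0$, so
it is movable.

\emph{Part (3).} A cluster of colour other than $c$ lies in $D$. Fill its holes. The
resulting set has a closed, square-connected boundary, and it is a cell unless that
boundary has more than $r$ edges. By \eqref{eq:pure}, this happens somewhere with
probability at most $dN\sum_{s>r}(\kappa\eps)^s\le CNe^{-r}$.
\end{proof}

\section{Proof of the main result}\label{sec:final}

It remains to return from the cluster dynamics to Glauber dynamics.

\begin{lemma}\label{lem:compare}
If $f$ depends only on $\sigma$, then $\cE^*_\pi(f)\le N^2e^{Cr}\cE_\pi(f)$.
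\end{lemma}

\begin{proof}
A (V) move at $v$ fixes all other spins, so it contributes at most $\E_\pi\Var_vf$.
Define
\[
\Sigma=\E_{\bar\pi}\sum_{A}\sum_{c\ne1}\big(f(\sigma)-f(\sigma^{A\to c})\big)^2,
\]
where $A$ ranges over the small clusters of colour other than $1$. The (R) move
contributes at most $\Sigma$, by the Efron--Stein inequality. Each (E) move also
contributes at most $\Sigma$. To see this, in a class where $e$ is loose, bound the
variance by the mean squared distance to the value of $f$ at the state with $e$ open.
So $\cE^*_\pi(f)\le\cE_\pi(f)+(dN+1)\Sigma$.

To bound $\Sigma$, recolour $A$ one site at a time in lexicographic order. For
$v\in A$, let $\tilde\sigma$ be the configuration just before $v$ is recoloured. Obtain
$\tilde\omega$ from $\omega$ by closing the edges between the recoloured part and the
rest of $A$. Then $(\tilde\sigma,\tilde\omega)$ is a valid state.

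Let $H\supseteq A$ be a cell. Every edge that we closed meets
$H\cap\{z:z_1=v_1\}$, and at most $2dr$ edges meet that set. Hence
$\bar\pi(\sigma,\omega)\le e^{2d\beta r}\bar\pi(\tilde\sigma,\tilde\omega)$.

Given $(\tilde\sigma,\tilde\omega,v)$, there are at most $\kappa^r$ choices of $H$ and
$2^{2dr}$ choices of the edges to reopen. These determine $\omega$, and hence $A$. They
also determine $\sigma$, because $v$ still has the old colour of $A$. Telescoping and
Cauchy--Schwarz now give
\[
\Sigma\le Ne^{Cr}\sum_{v\in\Lambda}\sum_c\E_\pi\big(f(\sigma)-f(\sigma^{v\to c})\big)^2.
\]
The lemma follows from \eqref{eq:flip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\Lambda$ fit in a box of side $L$, with $L$ large. For a function $f$ of the
spins, Theorem~\ref{thm:cluster}, Lemma~\ref{lem:compare} and \eqref{eq:r} give
\[
\Var_\pi f=\Var_{\bar\pi}f\le n^C\cE^*_\pi(f)\le L^{C}\cE_\pi(f).
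\]

For a general $\Lambda$, the dynamics is a product over the connected components of
$\Lambda$, so its gap is the smallest of their gaps. Each component fits in a box of
side $L=\max\{|\Lambda|,L_0\}$, where $L_0=L_0(d,q,\beta)$ is large enough for the
preceding sections. Since $|\Lambda|\ge2$, the gap is at least $|\Lambda|^{-C}$.
Finally, $\log(1/\min_\sigma\pi(\sigma))\le C|\Lambda|$, so
$t_{\rm mix}\le|\Lambda|^{C}$.
\end{proof}

\end{document}
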